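# High-Precision Sub-sampled Newton Methods in Input-Sparsity Time for Arbitrary Designs with Slight Noise

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the high-precision minimization of $F(w)=\sum_{i=1}^n \ell_i(a_i^Tw)+R(w)$ when the data matrix $A\in\mathbb R^{n\times d}$ is tall and sparse. Least squares can be solved in input-sparsity time, $\tilde O(\mathrm{nnz}(A)+\mathrm{poly}(d))$. No such bound is known for logistic regression, support vector machines or quantile regression.

We prove one for **every** matrix $A$, provided that the data contain a slight amount of randomness. For classification, it suffices that each label is flipped independently with probability $\eta$. For quantile and Huber regression, it suffices that each row is missing with probability $\eta$. A nonlinear sub-sampled Newton method then converges globally at a fixed linear rate, using one pass per iteration and total time
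$$\tilde O\big(\mathrm{nnz}(A)+\mathrm{poly}(d)\sqrt{n/\eta}\,\big).$$
Thus flipping only $\mathrm{poly}(d)$ of the $n$ labels makes any instance solvable in nearly linear time. For inverse-polynomial accuracy, $O(1)$ passes and $O(\mathrm{nnz}(A)+\mathrm{poly}(d/\eta))$ time suffice.

The method stores about $\sqrt n$ rows. We show that this exponent is optimal among all algorithms that make few passes.

## 1 Introduction

This paper concerns the problem
$$\min_{w\in\mathcal C}\ F(w):=\sum_{i=1}^n f_i(w)+R(w),\tag{1}$$
where the $f_i$ and $R$ are convex, $\mathcal C\subset\mathbb R^d$ is convex, and $n\gg d$. The main case is the generalized linear model (GLM) $f_i(w)=\ell_i(a_i^Tw)$, where the $a_i$ are the rows of a sparse matrix $A$. We ask for *high precision*, meaning a cost that is polylogarithmic in the inverse accuracy.

Xu, Yang, Roosta-Khorasani, Ré and Mahoney [24] combine the exact gradient with a Hessian sampled according to leverage scores. Near the minimizer, their sub-sampled Newton method (SSN) reduces the error by a constant factor in time $\tilde O(\mathrm{nnz}(A)+d^2\kappa^{3/2})$, where $\kappa$ is the local condition number. This suggests a stronger goal.

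> Can (1) be solved from a cold start in time $\tilde O(\mathrm{nnz}(A)+\mathrm{poly}(d))$, with at most logarithmic dependence on the conditioning?

The obstacle is that the curvature of common losses is concentrated near a few points. A logistic or hinge term can look affine at the current iterate and bend sharply a short distance away. The current Hessian does not reveal which terms will do so, and in the worst case nearly all of them can.

We answer the question positively whenever the data contain slight noise of a kind that statistical data usually have already. The design matrix remains worst-case and is never perturbed. The argument has two parts.

First, we sample the *Bregman divergences* of the $f_i$ in place of their Hessians. The score of a term is its largest divergence on an ellipsoid that approximates the current sublevel set. For every convex problem, one such sample reduces the optimality gap by a fixed factor. The cost depends on the sum of the scores.

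Second, we show that noise reduces this sum to about $\sqrt n$. Draw a random near-optimal point $X$. If a term has a large score because of a nearby bend, then flipping its label shifts the law of $X$ in a predictable direction. So $X$ carries information about that label. But $X$ holds only $O(d\log(1/\epsilon))$ nats in total, which limits how many labels it can reflect.

| Method | Time, up to logarithms | Losses | Scope |
|---|---|---|---|
| SSN [24] | $\mathrm{nnz}(A)+d^2\kappa^{3/2}$ | smooth | local |
| Ball acceleration [7] | $(1+\Gamma^{2/3})(\mathrm{nnz}(A)+\mathrm{poly}(d))$ | logistic | worst case |
| Interior point [14] | $\sqrt d\,(\mathrm{nnz}(A)+d^2)$ | linear programs, $\ell_1$ | worst case |
| Interior point [4] | $nd+d^{2.5}$ | linear programs, $\ell_1$ | worst case |
| Interior point [15] | $nd+d^6\sqrt n$ | convex, given barriers | worst case |
| Sparsification [11] | $\mathrm{nnz}(A)+\mathrm{poly}(d)$ | $\ell_p$, fixed $p\in(1,2]$ | worst case |
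| **This paper** | $\mathrm{nnz}(A)+\mathrm{poly}(d)\sqrt{n/\eta}$ | logistic, hinge, quantile, Huber | any $A$, noise rate $\eta$ |

*Table 1: High-precision methods for tall problems. Here $\Gamma=\max_i\|a_i\|\cdot\|w_0-w^*\|$.*

### 1.1 Related work

Input-sparsity time for least squares is due to Clarkson and Woodruff [8]. High-precision extensions cover $\ell_p$ regression [6, 11], and smooth losses at a price polynomial in the ratio of their extreme second derivatives [2]. The closest algorithmic work is that of Jambulapati, Lee, Liu and Sidford [11], who sparsify the residual problems of iterative refinement [1]. Their high-precision results need growth conditions that fail for a loss with an affine or asymptotically affine piece.

For such losses, interior point methods run in nearly linear time on dense data [4, 15], but can lose a power of $d$ on sparse data. Sampling methods for quantile regression reach input-sparsity time at a cost polynomial in $1/\epsilon$ [25]. The closest statistical work is that of Portnoy and Koenker [20]. They reduce quantile regression to about $n^{2/3}$ rows, using asymptotics that require regularity of the design and the errors. We require neither.

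Several of our ingredients are borrowed. A sub-sampled objective corrected by the exact gradient appears in statistical preconditioning [21, 10]. Our scores are a local form of sensitivities [12]. The noise model is in the spirit of smoothed analysis [22]. The bound on the sum of the scores combines the classical $\sqrt n$ bound on the total influence of a monotone Boolean function [19] with mutual-information arguments from learning theory [23, 5].

The lower bound uses pointer chasing [17] and a chain of nearly orthogonal vectors reminiscent of [18]. Streaming lower bounds for worst-case linear programs appear in [3].

### 1.2 Main contributions

- We give a sub-sampled Newton-type method that converges globally, at a problem-independent linear rate, for all convex $f_i$, smooth or not (Theorem 8(a)).
- We prove that under noise of rate $\eta$, its scores sum to $\tilde O(\mathrm{poly}(d)\sqrt{n/\eta})$ at each level of accuracy, for every design (Theorem 7).
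- We deduce input-sparsity time for logistic regression, support vector machines, and quantile and Huber regression (Corollary 9 and Section 5). The noise rate appears only in the lower-order term. To our knowledge, these are the first such bounds for these losses at high precision with an arbitrary design.
- We show that, even with noise, about $\sqrt n$ memory is necessary for any algorithm that makes few passes (Theorem 10).

We do not settle the question for noise-free worst-case data. Our polynomials in $d$ are also large, so the results concern complexity rather than practical speed.

Section 2 gives the assumptions and Section 3 the algorithm. Section 4 states the results, and Section 5 applies them. Proofs are in the appendices.

## 2 Background

### 2.1 Notation

Fix a minimizer $w^*$ of (1), let $F^*=F(w^*)$, and put
$$S(\Delta)=\{w\in\mathcal C: F(w)\le F^*+\Delta\}.$$
For a center $c$ and an invertible matrix $B$, write $E(r)=\{c+Bx:\|x\|\le r\}$. We assume $d\ge2$ and set $\rho=2d^{3/2}$.

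The accuracy is $\epsilon\in(0,1/2]$ and the failure probability is $\delta\in(0,1/2]$. The notation $\tilde O$ hides powers of $\log(nd/(\epsilon\delta))$. Time is counted in real arithmetic operations.

**Definition 1 (Localizer).** The pair $(c,B)$ is a *$\Delta$-localizer* if $w^*\in E(1)$ and $E(1/\rho)\subset S(\Delta)$.

We use the ellipsoid method in two standard forms.

**Fact 2** (see [9]). Let $K\subset E(1)$ be closed and convex, with a separation oracle, and suppose $\mathrm{vol}\,K\ge\alpha^d\,\mathrm{vol}\,E(1)$. Each of the following takes $\mathrm{poly}(d)\log(2/\alpha)$ oracle calls and operations.

(a) Given values and subgradients of a convex $\phi$, find $\bar w\in K$ such that $\phi(\bar w)\le\sup_Q\phi$ for every $Q\subset K$ with $\mathrm{vol}\,Q\ge\alpha^d\,\mathrm{vol}\,E(1)$.

(b) Find $(c',B')$ whose ellipsoids satisfy $E'(1/\rho)\subset K\subset E'(1)$.

For (a), run the central-cut method until the volume falls below $\alpha^d\,\mathrm{vol}\,E(1)$, and return the best feasible center. For (b), test the points $c'\pm B'e_j/(2d)$ and make a shallow cut whenever one lies outside $K$.

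### 2.2 Assumptions

**Assumption 1 (Convexity and initialization).** The functions $f_i$ and $R$ are finite and convex on $\mathbb R^d$, and $\mathcal C$ is a convex body. Values and subgradients of $R$, and separation for $\mathcal C$, cost $\mathrm{poly}(d)$. We are given a number $V\ge\max_{\mathcal C}F-F^*$ and a pair $(w_0,B_0)$ with $E(1/\rho)\subset\mathcal C\subset E(1)$.

Such a pair is immediate for a ball or a box, and Fact 2(b) supplies one in general. The goal is to find $w$ with $F(w)\le F^*+\epsilon V$.

The next two assumptions are used only to bound the cost.

**Assumption 2 (Noise).** We have $f_i(w)=\ell_i^{\zeta_i}(a_i^Tw)$, where $\zeta_1,\dots,\zeta_n$ are independent bits with $\Pr[\zeta_i=1]\in[\eta,1-\eta]$. The nonzero rows $a_i$, the convex losses $\ell_i^0,\ell_i^1$, and $R,\mathcal C,V$ are fixed before $\zeta$ is drawn. Assumption 1 holds for every $\zeta$. A value or subgradient of a loss costs $O(1)$.

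The bit $\zeta_i$ may choose the label of row $i$, or decide whether that row is present. The algorithm sees only the realized losses and minimizes the realized objective.

**Assumption 3 (Losses).** There are $\nu\ge1$ and $\sigma\in(0,1]$ with the following property. For each $i$, the losses $\ell_i^0,\ell_i^1$ are $L_i$-Lipschitz, and there is a nonempty set $\mathcal Z_i\subset\mathbb R$ of at most $\nu$ *breakpoints* such that:

(i) On each component of $\mathbb R\setminus\mathcal Z_i$, each $\ell\in\{\ell_i^0,\ell_i^1\}$ either is $C^2$ with $\sup\ell''\le3\inf\ell''$, or is uniformly within $\epsilon V/n$ of an affine function.

(ii) The difference $\psi_i=\ell_i^1-\ell_i^0$ is monotone on each side of some point $u_i^\circ$, and almost everywhere
$$|\psi_i'(u)|\ge\sigma L_i\min\Big\{1,\frac{|u-u_i^\circ|}{\mathrm{dist}(u_i^\circ,\mathcal Z_i)}\Big\}.$$
The minimum is read as $1$ if $u_i^\circ\in\mathcal Z_i$.

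Part (ii) says that changing $\zeta_i$ changes the slope of the loss near its breakpoints. Section 5 verifies Assumption 3 for the four losses in the last row of Table 1.

## 3 Main Algorithm: SSN with Bregman Leverage Score Sampling

At a center $c$, choose subgradients $g_i\in\partial f_i(c)$ and set
$$D_i(w)=f_i(w)-f_i(c)-g_i^T(w-c),\qquad D(w)=\sum_{i=1}^nD_i(w).$$
Each $D_i$ is convex and nonnegative.

**Definition 3 (Bregman leverage scores).** Given $(c,B)$, a level $\Delta$ and a radius $r$, let
$$\tau_i(r)=\frac1\Delta\max_{w\in E(r)}D_i(w).$$

The algorithm has one tuning parameter, $\beta\ge4$, the factor gained in each iteration. The others are
$$T=\lceil\log_\beta(1/\epsilon)\rceil,\qquad\delta_0=\frac{\delta}{5T},\qquad\theta=\frac1{20\beta\rho},$$
$$k=\lceil2\log_\beta(n/\delta_0)\rceil,\qquad s=12\,\theta^{-2}\big(d\ln(3n)+\ln(2/\delta_0)\big).$$
It does not need to know $\eta$, $\nu$ or $\sigma$.

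**Algorithm 1.** For $t=0,\dots,T-1$:

1. Set $c=w_t$, $B=B_t$ and $\Delta=\beta^{-t}V$. Draw independent $x_1,\dots,x_k\sim N(0,I_d)$.
2. In one pass, accumulate $\sum_if_i(c)$ and $\sum_ig_i$, and compute
$$\hat\tau_i=\frac1\Delta\max_{j\le k,\ \pm}D_i(c\pm\beta Bx_j).$$
Put $i$ in the sample $\mathcal I$ independently with probability $q_i=\min\{1,s\hat\tau_i\}$.
3. Form the convex model
$$\tilde F(w)=\sum_{i=1}^n\big(f_i(c)+g_i^T(w-c)\big)+\sum_{i\in\mathcal I}\frac{D_i(w)}{q_i}+R(w).$$
4. Apply Fact 2(a) to $\tilde F$ on $K=\mathcal C\cap E(1)$, with $\alpha=1/(10\beta\rho)$, to obtain $\bar w$.
5. Apply Fact 2(b), with the same $\alpha$, to
$$K'=\{w\in K:\tilde F(w)\le\tilde F(\bar w)+0.4\,\Delta/\beta\}.$$
Call the result $(w_{t+1},B_{t+1})$.

Return $w_T$. If a subroutine exceeds its budget, report failure.

**Remark.** Suppose that the $f_i$ and $R$ are quadratic, with Hessians $A_i^TA_i$ and $Q$. Then $\tilde F$ is the SSN model of [24]. Take $H=\sum_iA_i^TA_i+Q$ and $B=\sqrt{2\Delta}\,H^{-1/2}$. For Gaussian $x$,
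$$\mathbb E\,D_i(c+Bx)/\Delta=\|A_iH^{-1/2}\|_F^2,$$
which is their block partial leverage score. Definition 3 extends this notion from a point to a region.

## 4 Theoretical Results

The total cost is the number of iterations times the cost of a pass and a subproblem. Lemma 4 controls the number of iterations. Theorem 5 controls the pass, and Theorems 6 and 7 control the size of the subproblem.

### 4.1 A sufficient condition for global linear convergence

The following condition takes the place of a spectral approximation of the Hessian:
$$|\tilde F(w)-F(w)|\le\theta\,\big(D(w)+\Delta\big)\quad\text{for all }w\in E(1).\tag{C}$$

**Lemma 4 (Structural result).** If $(c,B)$ is a $\Delta$-localizer and (C) holds, then Steps 4 and 5 return a $(\Delta/\beta)$-localizer.

### 4.2 Results for Bregman leverage score sampling

#### 4.2.1 Construction

**Theorem 5.** Let $\bar r=\beta\big(\sqrt d+\sqrt{2\ln(k/\delta_0)}\big)$. With probability at least $1-2\delta_0$,
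$$\tau_i(2)\le\hat\tau_i\le\tau_i(\bar r)\quad\text{for all }i.$$
For a GLM, Steps 1 and 2 take $O(k(\mathrm{nnz}(A)+d^2))$ time.

#### 4.2.2 Sampling size

**Theorem 6.** If $\hat\tau_i\ge\tau_i(2)$ for all $i$, then (C) holds with probability at least $1-\delta_0$ over the choice of $\mathcal I$.

The expected size of $\mathcal I$ is at most $s\sum_i\min\{1,\hat\tau_i\}$. Ordinary leverage scores sum to at most $d$, but this sum can be $n$. For example, let $f_i(w)=|e_1^Tw|$ and $R(w)=-n\,e_1^Tw$. Every term then has a kink on the boundary of a flat set of minimizers.

Our main technical result shows that noise prevents this behavior.

**Theorem 7 (Sum of the scores).** Suppose Assumptions 1–3 hold. Fix $\Delta\in[\epsilon V,V]$ and $r\ge1$, and put $\Lambda=5(d+1)r\rho$. There is a function $Y(\zeta)\ge0$ such that, for every $\zeta$ and every $\Delta$-localizer of the corresponding objective,
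$$\sum_{i=1}^n\min\{1,\tau_i(r)\}\le6dr^2\rho^2+4+Y(\zeta).$$
Moreover, for an absolute constant $C$,
$$\mathbb E\,Y\le C\,\frac\nu\sigma\,\Lambda^3\ln\frac\Lambda\epsilon\cdot\sqrt{\frac{n\,(1+d\ln(1/\epsilon))}{\eta}}.$$

The bound holds for all localizers at once. It therefore applies to the one found by the algorithm, which depends on $\zeta$.

### 4.3 Complexities

**Theorem 8.** Let $4\le\beta\le\max\{4,n\}$. Algorithm 1 makes $T=\lceil\log_\beta(1/\epsilon)\rceil$ passes over the data.

(a) Under Assumption 1, with probability at least $1-\delta$,
$$F(w_t)-F^*\le\beta^{-t}V\quad\text{for all }t\le T.$$
In particular, $F(w_T)\le F^*+\epsilon V$.

(b) Under Assumptions 1–3, the following holds with probability at least $1-\delta$ over the noise and the algorithm. The conclusion of (a) holds, every sample has at most
$$m=\tilde O\Big(\beta^5d^{14}\,\frac{\nu}{\sigma\delta}\sqrt{\frac n\eta}\Big)$$
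rows, and the total time is $O(Tk\,\mathrm{nnz}(A))+\tilde O(m\,\mathrm{poly}(d))$. The working memory is $m\,\mathrm{poly}(d)$ numbers.

**Corollary 9 (Input-sparsity time).** Suppose Assumptions 1–3 hold, $\sigma$ and $\delta$ are constants, and $\nu=O(\log(n/\epsilon))$.

(a) With $\beta=4$, Algorithm 1 uses $O(\log(1/\epsilon))$ passes and time
$$\tilde O\big(\mathrm{nnz}(A)+\mathrm{poly}(d)\sqrt{n/\eta}\big).$$
This is $\tilde O(\mathrm{nnz}(A))$ once $\eta n$ exceeds a fixed polynomial in $d$.

(b) If $\epsilon\ge n^{-O(1)}$, then with $\beta=\max\{4,n^{1/50}\}$ it uses $O(1)$ passes and time
$$O\big(\mathrm{nnz}(A)+\mathrm{poly}(d/\eta)\big).$$

### 4.4 Comparison with the best possible sampling size

Local SSN uses a sample whose size is essentially independent of $n$. A global method for our class of problems cannot achieve this, however it summarizes the data.

**Theorem 10.** For every $p\ge1$ there are infinitely many $n$, with $d=O(p^3\log n)$, for which the following holds. Consider least absolute deviation regression over $[-1,1]^d$, with $V=5n$, where each of $n$ rows is kept independently with probability $1/2$. Suppose a $p$-pass streaming algorithm reaches accuracy $\epsilon=1/n$ with probability at least $3/4$ on every such instance. Then it uses $\Omega(\sqrt n/p^{7/2})$ bits of memory.

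When $p$ is polylogarithmic in $n$, so is $d$. In that regime Theorem 8 stores $\tilde O(\sqrt n)$ numbers, and Theorem 10 requires $\sqrt n/\mathrm{polylog}(n)$ bits.

## 5 Applications to Generalized Linear Models

**Ridge logistic regression and support vector machines.** Let
$$F(w)=\sum_{i=1}^n\ell(y_ia_i^Tw)+\lambda\|w\|^2,$$
where $\ell(u)=\ln(1+e^{-u})$ or $\ell(u)=(1-u)_+$. Assume only that, given $A$, the labels $y_i\in\{\pm1\}$ are independent with $\Pr[y_i=1]\in[\eta,1-\eta]$. These probabilities may depend on $i$ and $A$ arbitrarily. This covers misspecified models, as well as adversarial labels followed by random flips.

Take $\ell_i^0(u)=\ell(u)$, $\ell_i^1(u)=\ell(-u)$ and $L_i=\sigma=1$.

- For the hinge loss, let $\mathcal Z_i=\{\pm1\}$. Both losses are affine on each component, and $\psi_i'\in\{1,2\}$.
- For the logistic loss, let $\mathcal Z_i$ be the integers of absolute value at most $\lceil\ln(n/\epsilon)\rceil$. Since $|\ell'''|\le\ell''$, the second derivative varies by a factor of at most $e$ on each unit interval. On the two tails, each loss is within $\epsilon/n$ of an affine function. Also $\psi_i(u)=u$.

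Since $F(0)\le n$, the ball $\mathcal C$ of radius $\sqrt{n/\lambda}$ contains the unconstrained minimizer. The value
$$V=n\big(2+\max_i\|a_i\|\sqrt{n/\lambda}\big)\ge1$$
is valid for all labels. Corollary 9 therefore applies, and the output satisfies
$$\lambda\|w_T-w^*\|^2\le F(w_T)-F^*\le\epsilon V.$$
For any prescribed absolute error, $\lambda$ and the row norms enter the cost only through logarithms.

**Quantile and Huber regression.** Start from any data set, and drop each row independently with probability $\eta\le1/2$. Take $\ell_i^0=0$, let $\ell_i^1$ be the loss with response $b_i$, and set $u_i^\circ=b_i$.

- For the quantile loss at level $\gamma$, use $\mathcal Z_i=\{b_i\}$, $L_i=1$ and $\sigma=\min\{\gamma,1-\gamma\}$.
- For the Huber loss with threshold $h$, use $\mathcal Z_i=\{b_i\pm h\}$, $L_i=h$ and $\sigma=1$.

For $V$, take $\mathrm{diam}(\mathcal C)\sum_iL_i\|a_i\|$ plus the range of $R$ on $\mathcal C$. By Corollary 9(a), deleting $\mathrm{poly}(d)$ random rows from a sufficiently tall instance makes it solvable in time $\tilde O(\mathrm{nnz}(A))$.

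No deletion is needed for an i.i.d. sample of Poisson$(n)$ size. Such a sample has the law of a fair thinning of a Poisson$(2n)$ sample. The latter has at most $4n$ points except with probability $e^{-\Omega(n)}$, and the algorithm never touches the absent rows. The bounds thus hold for **every** distribution of $(a,b)$ with a known bound on $\|a\|$, which enters only through $V$. No density, linear model or eigenvalue condition is required.

## 6 Conclusions

Sampling Bregman divergences turns sub-sampled Newton into a global method for smooth and nonsmooth losses. With slight noise in the data, it solves the standard GLMs to high precision in input-sparsity time for every design. Its sample size has the optimal exponent in $n$. It remains open to reduce the powers of $d$, and to decide whether input-sparsity time is possible without any noise.

## References

[1] D. Adil, R. Kyng, R. Peng, S. Sachdeva. Iterative refinement for $\ell_p$-norm regression. SODA, 2019.

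[2] N. Agarwal, S. Kakade, R. Kidambi, Y. T. Lee, P. Netrapalli, A. Sidford. Leverage score sampling for faster accelerated regression and ERM. arXiv:1711.08426.

[3] S. Assadi, N. Karpov, Q. Zhang. Distributed and streaming linear programming in low dimensions. arXiv:1903.05617.

[4] J. van den Brand, Y. T. Lee, Y. P. Liu, T. Saranurak, A. Sidford, Z. Song, D. Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. STOC, 2021.

[5] Y. Bu, S. Zou, V. Veeravalli. Tightening mutual information-based bounds on generalization error. IEEE J. Sel. Areas Inf. Theory, 2020.

[6] S. Bubeck, M. B. Cohen, Y. T. Lee, Y. Li. An homotopy method for $\ell_p$ regression provably beyond self-concordance and in input-sparsity time. arXiv:1711.01328.

[7] Y. Carmon, A. Jambulapati, Q. Jiang, Y. Jin, Y. T. Lee, A. Sidford, K. Tian. Acceleration with a ball optimization oracle. NeurIPS, 2020.

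[8] K. Clarkson, D. Woodruff. Low rank approximation and regression in input sparsity time. STOC, 2013.

[9] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.

[10] H. Hendrikx, L. Xiao, S. Bubeck, F. Bach, L. Massoulié. Statistically preconditioned accelerated gradient method for distributed optimization. ICML, 2020.

[11] A. Jambulapati, J. R. Lee, Y. P. Liu, A. Sidford. Sparsifying generalized linear models. arXiv:2311.18145.

[12] M. Langberg, L. Schulman. Universal $\varepsilon$-approximators for integrals. SODA, 2010.

[13] M. Ledoux, M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.

[14] Y. T. Lee, A. Sidford. Efficient inverse maintenance and faster algorithms for linear programming. FOCS, 2015.

[15] Y. P. Liu, R. Peng, C. Tang, A. Weng, J. Yang. Adaptive matrix sparsification and applications to empirical risk minimization. arXiv:2512.02003.

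[16] L. Lovász, S. Vempala. The geometry of logconcave functions and sampling algorithms. Random Structures & Algorithms, 2007.

[17] X. Mao, G. Yang, J. Zhang. Gadgetless lifting beats round elimination: improved lower bounds for pointer chasing. arXiv:2411.10996.

[18] A. Nemirovski. On parallel complexity of nonsmooth convex optimization. J. Complexity, 1994.

[19] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.

[20] S. Portnoy, R. Koenker. The Gaussian hare and the Laplacian tortoise. Statistical Science, 1997.

[21] O. Shamir, N. Srebro, T. Zhang. Communication-efficient distributed optimization using an approximate Newton-type method. ICML, 2014.

[22] D. Spielman, S.-H. Teng. Smoothed analysis of algorithms. J. ACM, 2004.

[23] A. Xu, M. Raginsky. Information-theoretic analysis of generalization capability of learning algorithms. NeurIPS, 2017.

[24] P. Xu, J. Yang, F. Roosta-Khorasani, C. Ré, M. W. Mahoney. Sub-sampled Newton methods with non-uniform sampling. arXiv:1607.00559.

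[25] J. Yang, X. Meng, M. W. Mahoney. Quantile regression for large-scale applications. arXiv:1305.0087.

## Appendix A: Results on Bregman Leverage Scores

This appendix proves Theorem 7. Fix $\Delta\in[\epsilon V,V]$. For each $\zeta$, let $\pi^\zeta$ be the probability measure on $\mathcal C$ with density proportional to $e^{-F/\Delta}$. This measure is used only in the analysis. By convexity,
$$w^*+\epsilon(\mathcal C-w^*)\subset S(\Delta).\tag{2}$$

### A.1 Three lemmas on the Gibbs measure

Draw $\zeta$, and then draw $X\sim\pi^\zeta$. Let $P_i^b$ be the law of $X$ given $\zeta_i=b$, and let $\mathrm{TV}_i$ be the total variation distance between $P_i^0$ and $P_i^1$.

**Lemma 11.** $\displaystyle\sum_{i=1}^n\mathrm{TV}_i\le\sqrt{n(1+d\ln(1/\epsilon))/\eta}$.

*Proof.* By (2),
$$\int_{\mathcal C}e^{-(F-F^*)/\Delta}\ge e^{-1}\epsilon^d\,\mathrm{vol}\,\mathcal C.$$
So $\pi^\zeta$ has density at most $e\,\epsilon^{-d}$ with respect to the uniform measure $\mathcal U$ on $\mathcal C$. Since the bits are independent, the mutual informations satisfy
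$$\sum_iI(\zeta_i;X)\le I(\zeta;X)\le\mathbb E\,\mathrm{KL}(\pi^\zeta\|\mathcal U)\le1+d\ln(1/\epsilon).$$

Let $p=\Pr[\zeta_i=1]$ and let $P$ be the law of $X$. The total variation distances from $P_i^1$ and $P_i^0$ to $P$ are $(1-p)\mathrm{TV}_i$ and $p\,\mathrm{TV}_i$. Pinsker's inequality gives
$$I(\zeta_i;X)=p\,\mathrm{KL}(P_i^1\|P)+(1-p)\,\mathrm{KL}(P_i^0\|P)\ge2p(1-p)\mathrm{TV}_i^2\ge\eta\,\mathrm{TV}_i^2.$$
Sum over $i$ and apply Cauchy–Schwarz. ∎

**Lemma 12.** Fix $\zeta$ and $a\ne0$. Let $\bar u$ and $\omega$ be the mean and standard deviation of $a^TX$ under $\pi=\pi^\zeta$. Then
$$|a^Ty-\bar u|\le5(d+1)\omega\quad\text{for every }y\in S(\Delta).$$

*Proof.* Let $\phi(x)=\frac{d}{d+1}x+\frac1{d+1}y$. This map sends $\mathcal C$ into itself and has Jacobian at least $1/e$. For $x\in\mathcal C$ we have $F(y)\le F(x)+\Delta$, so $F(\phi(x))\le F(x)+\Delta/2$. Hence $\pi(\phi(H))\ge e^{-3/2}\pi(H)$ for measurable $H\subset\mathcal C$.

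Take $H=\{x\in\mathcal C:|a^Tx-\bar u|\le2\omega\}$. Chebyshev's inequality gives $\pi(H)\ge3/4$, so $\pi(\phi(H))>1/9$. By Chebyshev's inequality again, some $x\in H$ has $|a^T\phi(x)-\bar u|\le3\omega$. Therefore $|a^Ty-\bar u|/(d+1)\le3\omega+2\omega$. ∎

**Lemma 13.** Let $\pi$ be a probability measure, $G$ a bounded function, and $\pi'\propto e^{-G}\pi$. Let $H$ be an event with $G\le0$ on $H$ and $G\ge0$ off $H$. Then $\pi'(H)\ge\pi(H)$.

If also $\pi(G\le-x)\ge1/8$ and $\pi(G\ge y)\ge1/8$ for some $x,y>0$, then
$$\pi'(H)-\pi(H)\ge\frac{\min\{1,x+y\}}{120}.$$

*Proof.* The first claim holds because $e^{-G}\ge1$ on $H$ and $e^{-G}\le1$ off $H$.

For the second, put $p=\pi(H)\in[1/8,7/8]$, $x'=1-e^{-x}$ and $y'=1-e^{-y}$. Then
$$\int_He^{-G}d\pi\ge p+\frac{x'}8,\qquad\int_{H^c}e^{-G}d\pi\le1-p-\frac{y'}8.$$
It follows that
$$\pi'(H)-p\ge\frac{((1-p)x'+py')/8}{1+(x'-y')/8}\ge\frac{x'+y'}{72}\ge\frac{1-e^{-x-y}}{72}.$$
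Finally, $1-e^{-z}\ge0.6\min\{1,z\}$ for $z\ge0$. ∎

### A.2 Proof of Theorem 7

**Step 1: definition of $Y$.** Let $\pi^{i\to b}$ be the Gibbs measure with $\zeta_i$ set to $b$ and the other bits unchanged. Then
$$\pi^{i\to1}\propto e^{-\psi_i(a_i^Tw)/\Delta}\,\pi^{i\to0}.$$
For $u\in\mathbb R$, define
$$H_{i,u}=\{w:\psi_i(a_i^Tw)\le\psi_i(u)\},\qquad\mathrm{Inf}_i(u)=\pi^{i\to1}(H_{i,u})-\pi^{i\to0}(H_{i,u}).$$
Lemma 13, applied with $G=(\psi_i(a_i^Tw)-\psi_i(u))/\Delta$, shows that $\mathrm{Inf}_i(u)\ge0$. The set $H_{i,u}$ does not depend on $\zeta$. By independence of the bits,
$$\mathbb E\,\mathrm{Inf}_i(u)=P_i^1(H_{i,u})-P_i^0(H_{i,u})\le\mathrm{TV}_i.\tag{3}$$

Let $W_i$ be the length of the interval $a_i^T\mathcal C$, and put $\omega_i^0=\epsilon W_i/(10(d+1))$. Define a deterministic measure on $\mathbb R$ by
$$\mu_i(du)=\sum_{z\in\mathcal Z_i}\frac{\mathbf 1\{|u-z|\le2\Lambda W_i\}}{|u-z|+\omega_i^0}\,du.$$
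Its total mass is at most $2\nu\ln(1+20(d+1)\Lambda/\epsilon)\le6\nu\ln(\Lambda/\epsilon)$.

With $C_1=16\cdot120\cdot160$, set
$$Y=\frac{C_1\Lambda^3}{\sigma}\sum_{i=1}^n\int\mathrm{Inf}_i(u)\,\mu_i(du).$$
The stated bound on $\mathbb E\,Y$ follows from (3) and Lemma 11.

Now fix $\zeta$ and a $\Delta$-localizer $(c,B)$. Let $J_i=a_i^TE(r)$. This is the interval with center $a_i^Tc$ and half-length $r\|B^Ta_i\|$.

**Step 2: rows for which $J_i$ contains no breakpoint.** For any $h$,
$$D_i(c+h)\le D_i(c+h)+D_i(c-h)=f_i(c+h)+f_i(c-h)-2f_i(c).\tag{4}$$
If the realized loss is within $\epsilon V/n$ of an affine function on $J_i$, then (4) gives $\tau_i(r)\le4/n$. These rows contribute at most $4$ in total.

For the remaining rows, $\sup\ell''\le3\inf\ell''$ on $J_i$. Taylor's theorem gives
$$\Delta\tau_i(r)\le\tfrac32\,(\inf\ell'')\,r^2\|B^Ta_i\|^2\le3r^2\rho^2\sum_{j=1}^dD_i(c+Be_j/\rho).$$
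For $h=Be_j/\rho$, both $c+h$ and $c-h$ lie in $S(\Delta)$. Summing (4) over all rows and using convexity of $R$,
$$D(c+h)\le F(c+h)+F(c-h)-2F(c)\le2\Delta.$$
These rows therefore contribute at most $6dr^2\rho^2$.

**Step 3: rows for which $J_i$ contains a breakpoint $z$.** Let $\bar u$ and $\omega$ be the mean and standard deviation of $U=a_i^TX$ under $\pi^\zeta$. By (2) and Lemma 12, $\omega_i^0\le\omega\le W_i$.

Lemma 12 also places $a_i^TE(1/\rho)$ within $5(d+1)\omega$ of $\bar u$. Dilating this interval about its center by $r\rho\ge1$ gives $J_i\subset[\bar u-\Lambda\omega,\bar u+\Lambda\omega]$. Since the loss is $L_i$-Lipschitz,
$$|z-\bar u|\le\Lambda\omega,\qquad\Delta\tau_i(r)\le2L_i\Lambda\omega.\tag{5}$$

The law of $U$ is log-concave by Prékopa's theorem. A log-concave density on $\mathbb R$ with standard deviation $\omega$ is bounded by $1/\omega$ [16, Lemma 5.5].

The interval $[\bar u-2\omega,\bar u+2\omega]$ has mass at least $3/4$, so its part on one side of $u_i^\circ$ has mass at least $3/8$. Split that part into three consecutive intervals, each of mass at least $1/8$. Each has length at least $\omega/8$, and $\psi_i$ is monotone on their union. Let $(u_1,u_2)$ be the middle interval.

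For $u\in(u_1,u_2)$ we have
$$|u-u_i^\circ|\ge\omega/8,\qquad|u-z|\le(\Lambda+2)\omega.$$
Since $\Lambda\ge10$, the density of $\mu_i$ on this interval is at least $1/(2\Lambda\omega)$. Thus
$$\mu_i\big((u_1,u_2)\big)\ge\frac1{16\Lambda}.\tag{6}$$
The same two bounds give
$$\mathrm{dist}(u_i^\circ,\mathcal Z_i)\le|u-u_i^\circ|+|u-z|\le10\Lambda\,|u-u_i^\circ|.$$
By Assumption 3(ii), $|\psi_i'|\ge\sigma L_i/(10\Lambda)$ almost everywhere on $(u_1,u_2)$. Together with (5), this yields
$$\frac{|\psi_i(u_2)-\psi_i(u_1)|}{\Delta}\ge\frac{\sigma L_i\omega}{80\Lambda\Delta}\ge\frac{\sigma\,\tau_i(r)}{160\Lambda^2}.\tag{7}$$

Fix $u\in(u_1,u_2)$, and let $G$ be as in Step 1. We apply Lemma 13 to $\pi=\pi^\zeta$. If $\zeta_i=0$, use the pair $(G,H_{i,u})$. If $\zeta_i=1$, use $(-G,H_{i,u}^c)$. In both cases the increase in probability equals $\mathrm{Inf}_i(u)$.

The two outer intervals supply the two events of mass at least $1/8$, with $x+y$ equal to the left side of (7). Hence
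$$\mathrm{Inf}_i(u)\ge\frac{\sigma}{120\cdot160\,\Lambda^2}\min\{1,\tau_i(r)\}.$$
Integrate this bound using (6), and recall that $\mathrm{Inf}_i\ge0$ everywhere. We obtain
$$\min\{1,\tau_i(r)\}\le\frac{C_1\Lambda^3}\sigma\int\mathrm{Inf}_i\,d\mu_i.$$
So these rows contribute at most $Y$. ∎

## Appendix B: Proofs

### B.1 Proof of Lemma 4

Let $g=\sum_ig_i+g_R$ with $g_R\in\partial R(c)$, so that $g\in\partial F(c)$. For $w\in K$, the point $w'=c-(w-c)/\rho$ lies in $S(\Delta)$. Hence
$$-g^T(w-c)=\rho\,g^T(w'-c)\le\rho\,(F(w')-F(c))\le\rho\Delta.$$
By convexity of $R$,
$$D(w)\le F(w)-F(c)-g^T(w-c)\le F(w)-F^*+\rho\Delta.$$
Put $\xi=\Delta/(10\beta)$. Since $\theta\le1/4$ and $\theta(\rho+1)\Delta\le\xi$, condition (C) gives
$$|\tilde F(w)-F(w)|\le\tfrac14(F(w)-F^*)+\xi\quad\text{for all }w\in K.\tag{8}$$

Let $Q=w^*+\frac1{10\beta}(E(1/\rho)-w^*)$. By convexity, $Q\subset K\cap S(\xi)$. Also $\mathrm{vol}\,Q=\alpha^d\,\mathrm{vol}\,E(1)$.

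By (8), $\tilde F\le F^*+\frac94\xi$ on $Q\cup\{w^*\}$, and $\tilde F\ge F^*-\xi$ on $K$. Fact 2(a) therefore gives
$$F^*-\xi\le\tilde F(\bar w)\le F^*+\tfrac94\xi.$$
The level defining $K'$ is $\tilde F(\bar w)+4\xi$, which lies between $F^*+3\xi$ and $F^*+\frac{25}4\xi$.

Thus $K'$ contains $Q$ and $w^*$, and Fact 2(b) applies. For $w\in K'$, (8) gives $\frac34(F(w)-F^*)\le\frac{29}4\xi$. So $K'\subset S(10\xi)=S(\Delta/\beta)$.

The new outer ellipsoid contains $K'$, and hence $w^*$. The new inner ellipsoid lies in $K'\subset S(\Delta/\beta)$. ∎

### B.2 Proof of Theorem 5

Fix $i$, and let $\phi(x)=D_i(c+Bx)$. Let $x^*$ maximize $\phi$ over $\|x\|\le2$, and take $h\in\partial\phi(x^*)$. Whenever $h^Tx\ge2\|h\|$,
$$\phi(x)\ge\phi(x^*)+h^T(x-x^*)\ge\phi(x^*).$$
If $h=0$, every probe satisfies this condition. Otherwise, both probes $\pm\beta x_j$ fail it with probability
$$\Pr\big[|N(0,1)|<2/\beta\big]\le2/\beta\le\beta^{-1/2}.$$
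So the probability that $\hat\tau_i<\tau_i(2)$ for some $i$ is at most $n\beta^{-k/2}\le\delta_0$.

By Gaussian concentration, $\beta\|x_j\|\le\bar r$ for all $j$ except with probability $\delta_0$. On that event $\hat\tau_i\le\tau_i(\bar r)$.

Forming the probes costs $O(kd^2)$. Each row then needs $O(k)$ sparse vector operations and loss evaluations. ∎

### B.3 Proof of Theorem 6

Rows with $q_i=1$ cause no error. Rows with $q_i=0$ have $D_i=0$ on $E(2)$. Let $\mathcal J=\{i:0<q_i<1\}$. On $E(1)$,
$$\tilde F-F=Z:=\sum_{i\in\mathcal J}\Big(\frac{\mathbf 1\{i\in\mathcal I\}}{q_i}-1\Big)D_i.$$
Put $D_{\mathcal J}=\sum_{i\in\mathcal J}D_i\le D$.

For $i\in\mathcal J$, the convex function $D_i/q_i$ takes values in $[0,\Delta/s]$ on $E(2)$. It is therefore $(\Delta/s)$-Lipschitz on $E(1)$ in the norm $\|B^{-1}\cdot\|$. So $Z$ and $D_{\mathcal J}$ are both $(n\Delta/s)$-Lipschitz there.

At a fixed point, the summands of $Z$ are independent, centered and bounded by $\Delta/s$. Their total variance is at most $D_{\mathcal J}\Delta/s$. Bernstein's inequality gives
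$$\Pr\big[|Z|>\tfrac\theta2(D_{\mathcal J}+\Delta)\big]\le2e^{-\theta^2s/12}=\delta_0(3n)^{-d}.$$

Take a union bound over a $(1/n)$-net of $E(1)$ of size at most $(3n)^d$. Moving to the nearest net point changes $Z$ and $D_{\mathcal J}$ by at most $\Delta/s$. Since $s\ge4/\theta$, everywhere on $E(1)$ we have
$$|Z|\le\tfrac\theta2(D_{\mathcal J}+\Delta)+2\Delta/s\le\theta(D+\Delta).\qquad∎$$

### B.4 Proof of Theorem 8 and Corollary 9

Since $S(V)=\mathcal C$, the initial pair is a $V$-localizer. Condition on the data and on the earlier iterations. By Theorems 5 and 6 and Lemma 4, iteration $t$ turns a $\beta^{-t}V$-localizer into a $\beta^{-t-1}V$-localizer, except with probability $3\delta_0$. The center of a $\Delta$-localizer lies in $S(\Delta)$. A union bound proves Theorem 8(a).

For (b), the levels $\beta^{-t}V$ with $t<T$ are deterministic and lie in $[\epsilon V,V]$. Let $Y_t$ be the variable of Theorem 7 at level $\beta^{-t}V$ and radius $\bar r$. We use two further events in each iteration.

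- By Markov's inequality, $Y_t\le\mathbb EY_t/\delta_0$ except with probability $\delta_0$.
- Given the $q_i$, we have $\mathbb Ee^{|\mathcal I|}\le e^{2\sum_iq_i}$. So $|\mathcal I|\le2\sum_iq_i+\ln(1/\delta_0)$ except with probability $\delta_0$.

The total failure probability is at most $5T\delta_0=\delta$. Outside the failure event,
$$|\mathcal I|\le2s\big(6d\bar r^2\rho^2+4+\mathbb EY_t/\delta_0\big)+\ln(1/\delta_0).$$
Substituting $s=\tilde O(\beta^2d^4)$, $\bar r=\tilde O(\beta\sqrt d)$ and $\Lambda=\tilde O(\beta d^3)$ gives the bound $m$.

A value or subgradient of $\tilde F$ costs $O(md)+\mathrm{poly}(d)$. Steps 4 and 5 need $\mathrm{poly}(d)\log(\beta d)$ of them. Together with Theorem 5, this gives the time and memory bounds.

Corollary 9(a) follows by setting $\beta=4$. Its last statement uses $\sqrt{n/\eta}=n/\sqrt{\eta n}$ and $n\le\mathrm{nnz}(A)$.

In Corollary 9(b), both $T$ and $k$ are $O(1)$, and $\beta^5=O(n^{1/10})$. After absorbing logarithms, the time is $O(\mathrm{nnz}(A)+n^{2/3}\Pi)$ with $\Pi=\mathrm{poly}(d/\eta)$. Finally, $n^{2/3}\Pi\le n+\Pi^3$. ∎

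### B.5 Proof of Theorem 10

In $K$-step pointer chasing, Alice holds $\phi_A:[N]\to[N]$ and Bob holds $\phi_B:[N]\to[N]$. Let $\phi_t=\phi_A$ for odd $t$ and $\phi_t=\phi_B$ for even $t$. Put $j_0=1$ and $j_t=\phi_t(j_{t-1})$. The task is to output the parity of $j_K$.

Every randomized $(K-1)$-round protocol in which Alice speaks first, with error at most $1/3$, communicates $\Omega(N/K)$ bits [17, Corollary 1.3]. We take $K=2p+1$ and $N$ large.

**The instance.** Let $\gamma=1/(20K)$ and $q=\lceil5\gamma^{-2}\ln N\rceil$, and write $\langle v,x\rangle=v^Tx/q$ on $\mathbb R^q$. By Hoeffding's inequality, there are $v_1,\dots,v_N\in\{\pm1\}^q$ with $|\langle v_i,v_j\rangle|\le\gamma$ for $i\ne j$.

The variable is $w=(x_0,\dots,x_K)\in[-1,1]^d$, where $d=(K+1)q=O(p^3\log N)$. Consider the affine forms
$$u_0=1-\langle v_1,x_0\rangle,\qquad u_{t,j}=\langle v_j,x_{t-1}\rangle-\langle v_{\phi_t(j)},x_t\rangle-2\gamma\quad(t\in[K],\ j\in[N]).$$
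Let $P(w)$ be the sum of their positive parts. The point with $x_t=v_{j_t}$ for all $t$ has $P=0$.

Conversely, suppose $P(w)\le1/10$. Adding $u_0$ and the forms $u_{t,j_{t-1}}$ gives
$$\langle v_{j_K},x_K\rangle\ge1-2\gamma K-P(w)\ge0.8.$$
For $j\ne j_K$,
$$\langle v_j+v_{j_K},x_K\rangle\le\|v_j+v_{j_K}\|_1/q\le1+\gamma,$$
so $\langle v_j,x_K\rangle\le1/4$. Thus $w$ determines $j_K$.

Each form $u$ takes values in $[-3,2]$ on the box, so $|u|+|u+3|=3+2u_+$. Include the two regression terms $|u|$ and $|u+3|$ for every form. This gives $M=2(KN+1)$ terms. Repeat each one $J=10^8KM$ times. Then
$$n=JM=O(K^3N^2).$$
Each term $|a_i^Tw-b_i|$ is at most $5$ on the box, with $\|a_i\|^2\le2/q$ and $|b_i|\le4$.

**The effect of deletion.** After each row is kept with probability $1/2$,
$$\mathbb EF=\text{const}+JP,\qquad F-\mathbb EF=\tfrac12\sum_i\varepsilon_i\,|a_i^Tw-b_i|,$$
where the $\varepsilon_i$ are independent uniform signs.

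The contraction principle [13, Theorem 4.12] states that composing the coordinates of a Rademacher sum with 1-Lipschitz maps vanishing at zero at most doubles its expected absolute supremum. Apply it to the maps $u\mapsto|u-b_i|-|b_i|$. This gives
$$\mathbb E\sup_w|F-\mathbb EF|\le\mathbb E\Big\|\sum_i\varepsilon_ia_i\Big\|_1+2\sqrt n\le\sqrt{2(K+1)n}+2\sqrt n\le4\sqrt{Kn}=\frac J{2500}.$$
With probability at least $0.99$, the supremum is at most $J/25$. On that event, any $w$ with $F(w)\le F^*+\epsilon V=F^*+5$ satisfies
$$JP(w)\le5+2J/25\le J/10.$$

**The protocol.** Place Alice's rows, those from $u_0$ and from odd $t$, before Bob's. Each player makes their own deletions. They simulate the streaming algorithm by exchanging its memory, and Bob announces the answer.

This takes $2p=K-1$ rounds and has error at most $1/4+1/100<1/3$. If the memory has $S$ bits, then $2pS=\Omega(N/K)$. Therefore
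$$S=\Omega(N/K^2)=\Omega(\sqrt n/p^{7/2}).\qquad∎$$
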